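\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Lyapunov stability and the Bruno condition]{Lyapunov stability and the Bruno condition for analytic Hamiltonians with two degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega\in\R^2$ satisfy $\omega_1\omega_2<0$. We prove that some real analytic Hamiltonian with two degrees of freedom has a Lyapunov unstable elliptic equilibrium of frequency $\omega$ if and only if $\omega_1/\omega_2$ is not a Bruno number. The unstable examples are Kolmogorov non-degenerate and arbitrarily close to an integrable Hamiltonian. Stability in the Bruno case requires no non-degeneracy assumption.

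For Lagrangian invariant tori there is no arithmetic obstruction: we give analytic unstable examples with any non-zero rotation vector.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic equilibrium of a Hamiltonian with two degrees of freedom and frequency vector $\omega$ is Lyapunov stable if $\omega_1\omega_2>0$, by conservation of energy. If $\omega_1\omega_2<0$ and $\omega$ is non-resonant, Arnold \cite{Ar} and Moser \cite{Mo,SM} proved stability under a twist condition on the zero energy level. Trujillo \cite{Tr} showed that Kolmogorov's non-degeneracy condition, which gives KAM stability, cannot replace this twist condition. For every $\omega$ with $\omega_1\omega_2<0$ he constructed near-integrable, Kolmogorov non-degenerate Gevrey Hamiltonians with an unstable equilibrium of frequency $\omega$, and he treated invariant tori as well.

Analytic examples have needed more degrees of freedom. The first unstable non-resonant equilibria are due to Fayad \cite{Fa}, who needs at least three degrees of freedom, and four for an arbitrary frequency. Farr\'e and Fayad \cite{FF} constructed unstable tori in three or more degrees of freedom. Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that, in five or more, integrable non-degenerate indefinite equilibria can be approximated by unstable ones. For analytic area-preserving maps, R\"ussmann \cite{Ru1} proved stability under the Bruno condition and Berger \cite{Be} constructed unstable elliptic fixed points. For flows with two degrees of freedom, R\"ussmann \cite{Ru2} showed that under the Bruno condition a zero energy level without twist can be normalized analytically, but this says nothing about stability on the neighbouring levels. Fayad and Krikorian \cite{FK} asked whether the twist condition is the optimal condition for stability in this setting. To our knowledge, neither an unstable non-resonant analytic example nor a stability theorem free of twist assumptions was known.

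In this work we determine exactly the frequencies for which the examples of \cite{Tr} can be made analytic. \emph{If $\omega_1\omega_2<0$, then all real analytic equilibria of frequency $\omega$ are Lyapunov stable if and only if $\omega_1/\omega_2$ is a Bruno number.} Instability is Theorem \ref{thm:unstable}, and stability is Theorem \ref{thm:stable}. In particular, for almost every $\omega$ the Gevrey regularity in \cite{Tr} cannot be improved to analyticity. For tori it always can (Theorem \ref{thm:torus}).

As in \cite{Tr}, the unstable orbits lie on a sequence of resonant energy levels. Selecting resonances with a conserved parameter is an idea of \cite{Fa,FF}; here the parameter is the energy itself. To reach every non-Bruno frequency we enlarge domains of holomorphy by cutting and gluing. This is a real symplectic counterpart of Yoccoz's construction of non-linearizable germs \cite{Yo} (see also \cite{PY}, and \cite{Be} for another use of deformed complex structures). The stability proof combines the classical iteration of Bruno and R\"ussmann \cite{Br,Ru2} with a positivity argument: when there is no twist, the reality of the Hamiltonian forces the resonances to be removable singularities.

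\section{Setting and notations}

\subsection{Hamiltonian flows near a fixed point}
On $\R^4$ we consider $\dot x_j=\partial_{y_j}H$, $\dot y_j=-\partial_{x_j}H$, with flow $\Phi^t_H$. Put
\[\xi_j=(x_j-iy_j)/\sqrt2=\sqrt{I_j}\,e^{i\phi_j}.\]
In the complex domain $\xi_j,\bar\xi_j$ are independent variables. We have $\dot f=\{f,H\}$, where $\{f,g\}=i\sum_j(f_{\xi_j}g_{\bar\xi_j}-f_{\bar\xi_j}g_{\xi_j})$. The origin is an \emph{elliptic equilibrium of frequency} $\omega$ if $H=\omega\cdot I+O(|\xi|^3)$. It is \emph{Lyapunov stable} if every neighbourhood of it contains the full orbits of all points of a smaller neighbourhood. The same definition applies to invariant tori. A Hamiltonian $h(I)+O(|\xi|^5)$ is \emph{Kolmogorov non-degenerate} if $\det\partial^2h(0)\ne0$. When $\omega_1\omega_2<0$ we write
\[\alpha=-\omega_1/\omega_2>0,\qquad L=I_2-\alpha I_1,\qquad\text{so that }\ \omega\cdot I=\omega_2L.\]

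\subsection{Time-periodic Hamiltonians}
We also use Hamiltonians $K(z,w,t)$, where $(z,w)\in\C^2$ plays the role of $(\xi,\bar\xi)$ and $t\in\C/2\pi\Z$. We write
\[c=zw,\qquad z=\sqrt c\,e^{i\theta},\qquad \lambda=c\,d\theta=(w\,dz-z\,dw)/2i.\]
An object is \emph{real} if it is compatible with the involution $(z,w,t)\mapsto(\bar w,\bar z,\bar t)$, parameters being conjugated too. The \emph{axis} is $\{z=w=0\}$, and $\cO_N$ denotes a function vanishing to order $N$ on it.

A \emph{canonical map} is a holomorphic map $\gamma$ preserving $t$, together with a function $S$ such that $\gamma^*\lambda-\lambda-dS$ is a multiple of $dt$. We set $\|\gamma\|=\sup(|\gamma-\id|+|S|)$, and define $\gamma^*K$ by
\[\gamma^*(\lambda-K\,dt)=\lambda-(\gamma^*K)\,dt+dS.\]
Then $\gamma$ sends orbits of $\gamma^*K$ to orbits of $K$, and $\gamma^*(K+K')=\gamma^*K+K'\circ\gamma$. The flow $\Phi_\chi^\tau$ of a function $\chi$, taken with $t$ frozen, is canonical, and
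\[\tfrac{d}{d\tau}\big|_{\tau=0}(\Phi^\tau_\chi)^*K=-D_K\chi,\qquad D_K\chi=\partial_t\chi+\{\chi,K\}.\]

\subsection{Bruno numbers}
An irrational $a$ with convergents $p_n/q_n$ is a \emph{Bruno number} if $\sum_n q_n^{-1}\log q_{n+1}<\infty$. Rational numbers are not Bruno. The condition is invariant under $GL(2,\Z)$. It is equivalent \cite{Br} to $\sum_n2^{-n}|\log\Delta_a(2^n)|<\infty$, where
\[\Delta_a(n)=\min\{|l-ka| : (k,l)\in\Z^2\setminus\{0\},\ |k|\le n\}.\]

\section{Instability in action-angle coordinates}

We begin with tori, where the use of the energy as a parameter is simplest. Let $(\theta,R)\in\T^2\times\R^2$ and $\T_0=\T^2\times\{0\}$.

\begin{thm}\label{thm:torus}
Let $\omega\in\R^2\setminus\{0\}$ and $N\ge3$. There is an analytic family of real analytic Hamiltonians $H_\epsilon=h(R)+O(\epsilon|R|^N)$ near $\T_0$, with $\partial h(0)=\omega$ and $\det\partial^2h(0)\ne0$, such that $\T_0$ is Lyapunov unstable for all $\epsilon\neq0$.
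\end{thm}

\begin{proof}
We may assume $\omega_2\ne0$. Let $g(\theta)=\sum_{k\in\Z^2}e^{-|k|}\cos(k\cdot\theta)$, and define $H=H_\epsilon$ near $\T_0$ implicitly by
\[\omega\cdot R=H(1+R_1)+\epsilon H^Ng(\theta).\]
Then $h=\omega\cdot R/(1+R_1)$ and $\det\partial^2h(0)=-\omega_2^2$. On the level $\{H=s\}$ the orbits are, up to a time change, those of
\[\dot\theta=(\omega_1-s,\omega_2),\qquad \dot R=\epsilon s^N\nabla g(\theta).\]
Take $s\ne0$ small with $(\omega_1-s)/\omega_2$ rational. The average of $g$ along the periodic flow in $\theta$ is a non-constant function, so $\nabla g$ has non-zero mean along some closed orbit. Over this orbit, start from the point of the level with $R_1=0$, which is $O(s)$-close to $\T_0$. Then $R$ drifts linearly and leaves a fixed neighbourhood of $0$.
\end{proof}

\section{Instability for elliptic equilibria}

\begin{thm}\label{thm:unstable}
Suppose that $\omega_1\omega_2<0$ and that $\omega_1/\omega_2$ is not a Bruno number. There is a complex ball $B$ centred at $0$ such that, for all $N\ge5$ and $\epsilon>0$, the origin is Lyapunov unstable for a real Hamiltonian
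\[H=h(I)+f,\qquad h(I)=\frac{\omega\cdot I}{1-3I_1-I_2},\]
where $f=O(|\xi|^N)$ is holomorphic on $B$ and bounded by $\epsilon$.
\end{thm}

\begin{remark}
We have $\det\partial^2h(0)=-(\omega_1-3\omega_2)^2\ne0$. So $H$ is Kolmogorov non-degenerate, and the equilibrium is KAM stable when $\omega$ is non-resonant.
\end{remark}

Here is the idea. Each energy level is described by a time-periodic Hamiltonian, and the energy $s$ moves its rotation number from an irrational $a$ to $a+s$. When $a+s=p_n/q_n$, a resonant term $sY$ pushes orbits outwards, provided that it dominates errors of order $s^2$. If $Y$ is bounded on a complex domain of thickness $m$ around the real disc, its size on the disc is at best about $e^{-mq_n}$. We therefore need $m$ to be smaller than $q_n^{-1}\log q_{n+1}$, and we create $Y$ on such a thin domain. We then show that each earlier convergent $p_k/q_k$ allows us, up to conjugacy, to thicken the domain by a multiple of $q_k^{-1}\log q_{k+1}$. Since the Bruno series diverges, we end up on a fixed domain. The outcome is the following.

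\begin{prop}\label{prop:periodic}
Let $a\in(0,1)$ be irrational and not Bruno, $N\ge3$ and $\epsilon>0$. There are real functions $P_0,P_1=\cO_N$, holomorphic and bounded by $\epsilon$ on $\{|z|,|w|,|\im t|<1\}$, and sequences $r_j\to0$, $0<|s_j|\le e^{-1/r_j}$, such that
\begin{equation}\label{eq:family}
K_s=(a+s)c+P_0+sP_1
\end{equation}
has the following property. If $2r_j<c_1\le1/4$ and $\tilde K$ is a smooth Hamiltonian that is $|s_j|^{3/2}$-close to $K_{s_j}$ in $C^1$ on the real annulus $\{r_j/2\le c\le c_1\}$, then an orbit of $\tilde K$ goes from $\{c\le2r_j\}$ to $\{c=c_1\}$.
\end{prop}

We first deduce the theorem from it.

\subsection{Proof of Theorem \ref{thm:unstable}}
The case $\alpha=p/q$ is classical. Take $f=\epsilon'\re Z$ with $Z=(\xi_1^q\xi_2^p)^N$ and $\epsilon'>0$ small. Then $L$ is a first integral, the set $\{L=0,\ \re Z=0\}$ is invariant, and on it $\dot I_1=\pm\epsilon'Nq|Z|$. This gives instability.

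Let now $\alpha$ be irrational. Put $a=1/(3+\alpha)$, which is not Bruno, and assume without loss that $N\ge4/a$. Take $K_s$ from Proposition \ref{prop:periodic}. By Proposition \ref{prop:cone}, after a change of coordinates that is close to the identity and analytic in $s$, we have $K_s=(a+s)c+P$, where $P$ contains only monomials $c^{j/2}e^{i(n\theta+lt)}$ with $j\ge N$ and $|l+an|\le aj/4$. Here $|n|\le j$ and $n\equiv j \bmod 2$. On $\{I_1,I_2>0\}$ use the coordinates
\[\theta=\phi_2,\quad t=3\phi_2-\phi_1,\quad c=3I_1+I_2,\quad E=-I_1.\]
They satisfy $I\cdot d\phi=c\,d\theta+E\,dt$ and $E+ac=aL$. We have $n\theta+lt=k\cdot\phi$ with $k=(-l,n+3l)$. Hence $|k|=|k_1|+|k_2|$ has the parity of $j$, and
\[|k|\le a|n|+(1-3a)|n|+aj\le(1-a)j\le j-4.\]
Put $u=aL/c$, so that $I_1=c(a-u)$ and $I_2=c(1-3a+3u)$. Our monomial equals
\[c^{(j-|k|)/2}\,(a-u)^{-|k_1|/2}\,(1-3a+3u)^{-|k_2|/2}\cdot I_1^{|k_1|/2}I_2^{|k_2|/2}e^{ik\cdot\phi},\]
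and the part after the dot is a monomial in $\xi,\bar\xi$. Summing, $P=c^2W(u,s,\xi)$. Here $W=O(\epsilon|\xi|^{N-4})$ is real analytic on a neighbourhood of $0$ that depends only on $a$, and $u$ is regarded as an independent variable.

Let $u_0(\xi)$ be the small analytic solution of $u_0+cW(u_0,0,\xi)=0$, and put
\[V=\frac{1-c-c^2W_s}{1+cW_u}\Big|_{(u_0,0,\xi)},\qquad H=\frac{aL-cu_0}{V}.\]
Then $H$ is analytic near $0$ and $\omega_2H/a=h+O(\epsilon|\xi|^N)$.

Let $s=s_j$ with $j$ large, and consider the level $\{H=s\}$ in the region $r_j/4\le c\le c_2$, with $c_2$ small and fixed. It is given by $u=u_0+sV/c$. Since $\partial_EH=1+O(\sqrt c)$ there, it is a graph $E=-\tilde K(c,\theta,t)$, and its orbits are those of $\tilde K$ up to a time change. On this graph
\[K_s-s-\tilde K=E+K_s-s=cu+sc-s+c^2W(u,s,\xi).\]
Substitute $u=u_0+sV/c$. By the choice of $u_0$ and $V$, the terms of order $0$ and $1$ in $s$ cancel, so this difference is $O(r_j^{-C}s^2)=o(|s|^{3/2})$ in $C^1$. By Proposition \ref{prop:periodic}, $H$ has an orbit going from $\{c\le4r_j\}$ to $\{c\ge c_2/4\}$. As $c$ is comparable to $|\xi|^2$, the origin is unstable. \qed

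\subsection{A scale of domains}
Fix $0<r<1/10$ and put $M=100/r$. For $m>0$ let
\[Q_m(c)=r+\sqrt{(c-r)^2+m^2},\qquad F^\pm_m(c)=Q_m(c)^{-1/2}e^{-Mm\pm4iMc},\]
with principal branches. These functions are holomorphic off $\{r+iy:|y|\ge m\}$, and their moduli extend continuously to $\C$. For $\re x\ge0$, the number $\sqrt{x^2+m^2}$ is within $m$ of $x$ and has real part at least $\re x$. Therefore
\begin{equation}\label{eq:Q}
\max(r,|\re c|)\le|Q_m|\le|c|+2|\re c-r|+m.
\end{equation}
Put $\tilde z=|z|e^{a\im t}$ and $\tilde w=|w|e^{-a\im t}$. Call $(m_+,m_-,\rho)$ \emph{admissible} if $1\le\rho\le2$ and $m/2\le m_\pm\le m\le20$, where $m=\max(m_+,m_-)$. Define
\[\Psi=\max_\pm\big\{\log(|F^\pm_{m_\pm}|\tilde z),\ \log(|F^\mp_{m_\pm}|\tilde w),\ |c|-\rho,\ |\im t|-\rho\big\},\]
\[\Omega(m_+,m_-,\rho)=\{\Psi<0\},\qquad \Omega_*(\rho)=\{|c|,|\im t|<\rho,\ \ \tilde z,\tilde w<10\}.\]
Note that $\Omega_*(\rho)\subset\Omega(10,10,\rho)$. Let $\D$ be the set of real points with $c\le3/4$. On $\D$ we have $\log|F^\pm_mz|\le-Mm$, so each $\Omega(m_+,m_-,\rho)$ is a neighbourhood of $\D$.

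\begin{lem}\label{lem:domains}
Let $(m_+,m_-,\rho)$ be admissible and $m'\in[m/2,2m]$. At every point where $\Psi\le\min(1,Mm/10)$:
\begin{enumerate}
\item $c$ is at distance at least $m/8$ from $\mathcal C=\{r+iy:|y|\ge m/2\}$;
\item $|\partial_c\log F^\pm_{m'}|\le5M$ and $-2M\le\partial_{m'}\log|F^\pm_{m'}|\le-M/2$;
\item $\log|cF^+_{m'}F^-_{m'}|\le-3Mm/2$ if $0.99m\le m'\le m$.
\end{enumerate}
This set is compact. On it $\Psi$ is plurisubharmonic and locally Lipschitz, with a constant depending only on $r$.
\end{lem}

\begin{proof}
Adding the logarithmic terms of $\Psi$ in pairs gives
\begin{equation}\label{eq:strip}
8M|\im c|\le2.2Mm+\tfrac12\log|Q_{m_+}Q_{m_-}/c^2|.
\end{equation}
If (1) fails, then $|\im c|\ge3m/8$ and $|\re c-r|\le m/8$, so $|c|\ge3r/4$. By \eqref{eq:Q} the last term of \eqref{eq:strip} is then at most $2m/r$, a contradiction.

By (1), $|(c-r)^2+m'^2|^{1/2}\ge m/8$. Thus $|\partial_{m'}Q_{m'}|\le16$ and $|\partial_cQ_{m'}|\le17$, which gives (2) because $|Q_{m'}|\ge r$.

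For (3) let $x=\log|c/Q_{m'}|$, so that $\log|cF^+_{m'}F^-_{m'}|=x-2Mm'$. By \eqref{eq:Q}, $x\le|\im c|/r$. By \eqref{eq:strip} and the bound on $\partial_{m'}Q_{m'}$, we have $8M|\im c|\le2.3Mm-x$. So either $x<0$, or $|\im c|\le m/3$ and $x\le Mm/100$. This proves (3).

The last assertions follow from (1) and (2), since a logarithmic term can realize the maximum only where it is at least $-2$.
\end{proof}

By (2), applied repeatedly, $\Omega(m_+,m_-,\rho)\subset\Omega(m',m',\rho)$ for $m\le m'\le20$.

\subsection{Extension and resonance}
Let $\beta_n=\min(1,q_n^{-1}\log q_{n+1})$, and call $n$ \emph{good} if $\beta_n\ge q_n^{-1/100}$. Since $q_n$ grows geometrically, the sum of $\beta_n$ over good indices diverges. In this subsection $n$ is good and large in terms of $r$ and $N$, and
\[p/q=p_n/q_n,\qquad\delta=a-p/q,\qquad\beta=\beta_n,\qquad\eta=q^{-1/20}.\]
Thus $1/(2qq_{n+1})\le|\delta|\le e^{-\beta q}$. Constants $C$, and those implicit in $O(\cdot)$, do not depend on $n$.

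A \emph{family of size $\sigma$ on $\Omega$} is an expression \eqref{eq:family} in which $P_0,P_1=\cO_N$ are real, holomorphic on $\Omega$ and bounded by $\sigma$. We say that $K$ is \emph{$n$-related} to $K'$ if for every real $|s|\le\delta^4$ there is a real canonical map $\Theta_s$, fixing the axis, such that
\begin{equation}\label{eq:related}
\|\Theta_s-\id\|_{C^1(\D)}\le e^{-\sqrt q},\qquad\|K_s-\Theta_s^*K'_s\|_{C^1(\D)}\le|\delta|^{-3}s^2.
\end{equation}

\begin{lem}\label{lem:ext}
Let $(m_+,m_-,\rho)$ be admissible with $m=m_+$ and $Mm>\beta/100$. Put $\mu=\beta/(10^4M)$. For every family $K'$ of size $|\delta|^5$ on $\Omega(m_+-\mu,m_-+\eta,\rho+\eta)$ there is a family $K$ of size $e^{-\sqrt q}$ on $\Omega(m_+,m_-,\rho)$ that is $n$-related to $K'$. The same holds with the signs $+$ and $-$ exchanged.
\end{lem}

\begin{proof}
We treat the first case; for the second, exchange $F^+$ and $F^-$.

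\smallskip\noindent\emph{Step 1: coordinates.}
Put $\nu=\eta/10$, $\kappa=3M\mu$, $X=\{\Psi<\nu\}$ and
\[F=e^\eta F^+_{m-\mu},\qquad\zeta=F(c)z,\qquad\ell=\log(|F|\tilde z),\qquad Z=\zeta^qe^{-ipt}.\]
Then $\log|Z|=q\ell+O(1)$ and $|\delta|\le e^{-2\kappa q}$. A star denotes the mirror image under the real involution. Since $\eta\ll\mu<m/100$, Lemma \ref{lem:domains} shows that $K'$ is defined on $\{\Psi,\ell,\ell^*<\eta\}$, and that
\[\ell\le\kappa\ \text{ on }X,\qquad\ell+\ell^*<-8\kappa\ \text{ on }\{\Psi<\eta\},\qquad\ell\le-5\kappa\ \text{ on }\D.\]
In particular the two \emph{wings} $\{\ell>-4\kappa\}$ and $\{\ell^*>-4\kappa\}$ of $X$ are disjoint. We describe everything on the first wing and define it on the second by reality.

On $\{z\ne0,\ c\notin\mathcal C\}$ we use the coordinates $(c,\zeta,t)$, with $\zeta=e^{i\vartheta}$. The forms $\lambda$ and $c\,d\vartheta$ differ by the differential of a function of $c$, so they define the same canonical maps. In these coordinates $\Psi=\max(\psi(c,\ell),|\im t|-\rho)$, where $\psi$ is $1$-Lipschitz in $\ell$. The function $\psi(c)=\psi(c,0)$ is continuous on $\C$, subharmonic off $\mathcal C$ and larger than $\eta$ on $\mathcal C$. It is locally $C$-Lipschitz on $\{\psi\le\eta\}\subset\{|c|\le3\}$.

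Introduce complex parameters $|s|\le|\delta|/q$ and $|u|\le\delta^{-2}$, and write temporarily $K'=(a+s)c+uP$ with $P=P_0+sP_1$. The shear
\[T(c,\zeta)=\Big(c+\frac{\delta}{\delta+s}Z,\ \zeta\Big)\]
is the time-one map of $i\delta Z/(q(\delta+s))$. It satisfies
\begin{equation}\label{eq:shear}
T^*\big((a+s)c\big)=(a+s)c+\delta Z.
\end{equation}
The functions $\Psi,c,\ell,Z$ are invariant under the circle action
\[\cR_\tau(z,w,t)=(e^{ip\tau}z,e^{-ip\tau}w,t+q\tau).\]

\smallskip\noindent\emph{Step 2: local Hamiltonians.}
Let $\Gamma=c+Z$ and $[x]=\min(1,\max(0,x))$. Define $\varphi:X\to[0,1]$ to be $1$ outside the wings, and on the first wing put
\[\varphi=[-3-\ell/\kappa]\ \text{ if }\ell\le-\nu,\qquad\varphi=[\psi(\Gamma)/\nu-4]\ \text{ if }\ell\ge-\nu.\]
If $\ell\le-\nu/2$, then $Z=O(e^{-\nu q/2})$. Hence $\psi(\Gamma)<3\nu$ and $\varphi=0$ for $-\nu\le\ell\le-\nu/2$. If $\ell\ge-\nu$ and $\psi(\Gamma)\le5\nu$, then $|Z|\le6$, so $|\ell|\le\nu$ and $\psi(c)<2\nu$; moreover the first coordinate of $T$ is $\Gamma+O(1/q)$. It follows that $\varphi$ is locally $q^C$-Lipschitz, and that $T$ maps the part of the wing where $\varphi<1$ into the domain of $K'$.

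Define $G=T^*K'$ on $\{\varphi<1\}$. On $\{\varphi>0\}$ define
\[G'=K'\ \text{ where }\ell,\ell^*<-3\kappa,\qquad G'=(a+s)c+\delta Z\ \text{ where }\ell>-\nu.\]
We look for a canonical map $\gamma$ on $\{0<\varphi<1\}$ with $\gamma^*G=G'$. Where $-4\kappa<\ell<-3\kappa$ we take $\gamma=T^{-1}$. On the remaining part $U=\{\ell>-\nu,\ 0<\varphi<1\}$ we use the following.

\begin{claim}
There is a canonical map $\gamma$ on $U$, holomorphic in $(s,u)$ and equal to the identity for $u=0$, such that $\gamma^*G=G'$ and $\|\gamma\|\le q^C\delta^2$.
\end{claim}

\begin{proof}[Proof of the Claim]
On $U$ we have $\psi(c)<2\nu$ and $4\nu<\psi(\Gamma)<5\nu$. Fix a point in each component of $\{\psi<2\nu\}$, and let $c_0$ be the one in the component of $c$. Using a grid whose mesh is a small multiple of $\nu$, we can join $c_0$ to $c$ inside $\{\psi<3\nu\}$ by a path of length $O(1/\nu)$. No loop in $\{\psi<3\nu\}$ winds around $\Gamma$. Indeed, the half-lines of $\mathcal C$ are unbounded and miss the loop, so the maximum principle applies to $\psi$ inside it. Integrating $d\log(\Gamma-\cdot)$ along the path, we obtain a single-valued holomorphic function $\phi$ on $U$ with
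\begin{equation}\label{eq:phi}
Z=(\Gamma-c_0)e^{i\phi},\qquad|\phi|=O(\nu^{-2})=O(q^{1/10}).
\end{equation}

Now regard $\Gamma$ as the first coordinate on the target of $T$. For each $c_0$, let $\mathcal U$ be the manifold of all $(\Gamma,\zeta,t,\phi)$ that satisfy the identity in \eqref{eq:phi} and
\[3\nu<\psi(\Gamma)<6\nu,\qquad|\im t|<\rho+2\nu,\qquad|\re\phi|+|\im\phi|<\sqrt q.\]
On $\mathcal U$ we have $\ell=O(q^{-1/2})$. Hence $P$ is defined there, with a margin $\nu/C$ in $\Gamma$ and in $t$. By \eqref{eq:phi}, $T|_U$ lifts to $\mathcal U$, at distance at least $q^{-C}$ from its boundary. By \eqref{eq:shear}, it suffices to find $g$ on $\mathcal U$ with $g^*K'=(a+s)\Gamma$ and to put $\gamma=T^{-1}gT$.

We take $g:(\Gamma,\vartheta+S_\Gamma)\mapsto(\Gamma+S_\vartheta,\vartheta)$, for a generating function $S$. In the variables $(\Gamma,\phi,t)$ the Hamilton--Jacobi equation reads
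\begin{equation}\label{eq:HJ}
S_t+q(\delta+s)S_\phi=-uP(\Gamma+qS_\phi,\vartheta,t).
\end{equation}
The action $\cR_\tau$ preserves $\Gamma$ and $\phi$. Decompose functions on $\mathcal U$ as $f=\sum f_l$, where $f_l\circ\cR_\tau=e^{il\tau}f_l$, and use the Banach algebra norm $\sum_l\sup|f_l|$. Thanks to the margins, $\partial_\Gamma^kP/k!$ has norm at most $q^C|\delta|^5(C/\nu)^k$.

With $b_l=l/(q^2(\delta+s))$, the linear equation $S_t+q(\delta+s)S_\phi=f$ is solved by
\[S_l=\frac1{q(\delta+s)}\int_{\phi_l}^{\phi}e^{ib_l(\phi'-\phi)}f_l\,d\phi'.\]
Here $\phi_l=i\sqrt q$ if $l/\delta\ge0$ and $\phi_l=-i\sqrt q$ otherwise, and we integrate along the segment, at fixed $\Gamma$ and $t$. The segment makes an angle at most $\pi/4$ with the vertical, so the kernel is bounded by $e^{-|b_l||\phi'-\phi|/2}$. Thus $\sup|S_l|\le2q\sup|f_l|/|l|$ for $l\ne0$. The equation then gives $\sup|q\partial_\phi S_l|\le4\sup|f_l|/|\delta|$ for all $l$.

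Hence \eqref{eq:HJ} is a fixed point equation for $qS_\phi$ with no loss of derivatives. On the ball of radius $|\delta|$ it is a contraction, with constant $q^C\delta^2$. Its solution satisfies $S=O(q^C\delta^2)$ and vanishes for $u=0$. Cauchy estimates finish the proof.
\end{proof}

\noindent\emph{Step 3: gluing.}
Altogether $\|\gamma\|\le q^Ce^{-3\kappa q}$, and $\kappa q\ge q^{0.9}$. Proposition \ref{prop:split} gives real canonical maps $\Phi,\Phi'$ with $\gamma\circ\Phi'=\Phi$ and $\|\Phi\|,\|\Phi'\|\le q^Ce^{-3\kappa q}$. The Hamiltonians $\Phi^*G$ and $\Phi'^*G'$ agree where both are defined. They therefore define a real holomorphic function $\hat K_{s,u}=(a+s)c+\cO_N$ on $\{\Psi<\nu/2\}$. It is bounded by a constant, because $|\delta Z|\le Ce^{-\kappa q}$ on $X$.

Let $u=0$. Each local Hamiltonian is then $(a+s)c+\delta Z_\bullet$ with $Z_\bullet\in\{0,Z,Z^*\}$, and $\gamma$ commutes with $\cR_\tau$. So $\Phi$ and $\Phi'$ are generated by functions $\chi$ with $D_{pc/q}\chi=0$, and they preserve the Hamiltonian $pc/q$. Consequently
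\[\hat K_{s,0}=\frac pqc+\big((\delta+s)c+\delta Z_\bullet\big)\circ\Phi,\]
and likewise for $\Phi'$. By the Schwarz lemma in $u$, we have $\hat K_{s,1}-\hat K_{s,0}=O(\delta^2)$. Thus at each point of $\{\Psi<0\}$, uniformly for $|s|\le|\delta|/q$,
\[\hat K_{s,1}=(a+s)c+\delta Z_\bullet+O(q^C|\delta|e^{-2\kappa q}),\]
where $Z_\bullet$ does not depend on $s$.

Let $K_s$ be the Taylor polynomial of degree one of $\hat K_{s,1}$ at $s=0$. By the Cauchy estimate in $s$, it is a family of size $q^Ce^{-\kappa q}\le e^{-\sqrt q}$, and $K_s-\hat K_{s,1}=O(q^2\delta^{-2}s^2)$. On the complex $1/q$-neighbourhood of $\D$ we have $\hat K_{s,1}=\Phi'^*K'_s$. This gives \eqref{eq:related} with $\Theta_s=\Phi'$.
\end{proof}

\begin{lem}\label{lem:res}
Let $m=\beta/(100M)$ and $1\le\rho\le2$. For every family $K'$ of size $|\delta|^5$ on $\Omega_*(\rho+\eta)$ there is a family $K$ of size $e^{-\sqrt q}$ on $\Omega(m,m,\rho)$, $n$-related to $K'$, such that
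\[\Big\|K_{-\delta}-\frac pqc+\delta Y\Big\|_{C^1(\D)}\le\delta^2,\qquad Y=2A(c)\cos(q\theta-pt).\]
Here $A\ge|\delta|^{1/20}$ on $[r,3/4]$ and $|\nabla Y|\le q^2$ on $\D$.
\end{lem}

\begin{proof}
On $\Omega(m,m,\rho)$ we have $\tilde z,\tilde w<|Q_m|^{1/2}e^{Mm}<3$. Therefore
\[Z=\big(Q_m^{-1/2}e^{-2Mm}z\big)^qe^{-ipt}\]
satisfies $Z=O(e^{-\beta q/100})$ and $|\nabla Z|\le Cq$ there. Put $Y=Z+Z^*$ and $\chi=(Z-Z^*)/(iq\delta)$, so that $D_{ac}\chi=Y$. With $P_0$ the coefficient of $K'$, define
\[K_s=K'_s+sD_{K'_0}\chi=K'_s+sY+s\{\chi,P_0\}.\]
The last bracket is $O(q^C\delta^4)$. This gives the size of $K$ and the estimate at $s=-\delta$. Taylor's formula for $(\Phi_\chi^{-s})^*K'_s$ gives \eqref{eq:related} with $\Theta_s=\Phi^{-s}_\chi$. Finally, $Q_m\le c+m$ on $[r,3/4]$, so there
\[A=(c/Q_m)^{q/2}e^{-2Mmq}\ge e^{-3Mmq}\ge|\delta|^{3/100}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:periodic}}
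We first choose a sequence of steps, with increasing good indices, grouped in blocks. In the $j$-th block $r=r_j=20^{-j}$. The block begins at an index that is large in terms of $r_j$, $N$ and $\epsilon$, with the triple $(10,10,\rho)$. Here $\rho=1$ for $j=1$, and afterwards $\rho$ is inherited from the previous block.

Run through the good indices $n$. As long as $Mm>\beta_n/100$, replace the triple as in Lemma \ref{lem:ext}: decrease the larger of $m_\pm$ by $\mu$, and increase the other one and $\rho$ by $\eta$. The triple stays admissible, since $\eta\ll\mu<m/100$ and $\sum\eta\le1$. The positive number $m_++m_-$ decreases by at least $\beta_n/(2\cdot10^4M)$. As $\sum\beta_n=\infty$, we reach a good index $n_j$ with $Mm\le\beta_{n_j}/100$. We assign Lemma \ref{lem:res} to this index, increase $\rho$ by $\eta$, and close the block. Put $s_j=p_{n_j}/q_{n_j}-a$.

Now fix $J$. Start with $K'_s=(a+s)c$ at the index $n_J$, and apply the lemmas in decreasing order of the indices. The domains match, by the inclusions stated before and after Lemma \ref{lem:domains}. So do the sizes: if $k<n$ are two of our indices, then
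\begin{equation}\label{eq:gap}
|\delta_k|\ge1/(2q_n^2),
\end{equation}
so $e^{-\sqrt{q_n}}\le|\delta_k|^5$. We end with a family $K^J$ of size $\epsilon$ on $\Omega_*(1)\supset\{|z|,|w|,|\im t|<1\}$. By Montel's theorem, a subsequence converges locally uniformly on the latter set to a family $K$.

Fix $j$, and write $s=s_j$ and $p/q=p_{n_j}/q_{n_j}$, so that $|s|\le\exp(-q^{0.99})$. Take $J\ge j$ such that $K^J_s$ is $s^2$-close to $K_s$ in $C^1$ on the real set $\{c\le1/2\}$. By \eqref{eq:gap}, the relation \eqref{eq:related} applies to this $s$ at every index before $n_j$, and the errors add up to $O(q^7s^2)$. The composition of the maps $\Theta_s$ is $C^1$-close to the identity and fixes the axis, so it changes $c$ by a factor in $[4/5,5/4]$. In the new coordinates, Lemma \ref{lem:res} shows that $\tilde K$ has the form
\[\frac pqc+sY+O(|s|^{3/2})\quad\text{in }C^1.\]
With $\phi=q\theta-pt$, its orbits satisfy
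\[\dot Y=O(q^2|s|^{3/2}),\qquad\dot c=2sqA\sin\phi+O(|s|^{3/2}).\]
Start at $c=r_j$ with $\cos\phi=0$ and $s\sin\phi>0$. Up to time $|s|^{-1.1}$, and as long as $c\ge r_j$, we have $|Y|=O(q^2|s|^{0.4})\le A$. So $|\cos\phi|\le1/2$, the sign of $\sin\phi$ is constant, and $\dot c\ge|s|^{1.05}$. The orbit therefore leaves the annulus through its outer boundary before that time. \qed

\section{Stability for elliptic equilibria}

\begin{thm}\label{thm:stable}
Let $H=\omega\cdot I+O(|\xi|^3)$ be real analytic near $0\in\R^4$. If $\omega_1/\omega_2$ is a Bruno number, then the origin is Lyapunov stable.
\end{thm}

We may assume that $\omega_1\omega_2<0$ and $\omega\cdot I=L$. The Hamiltonian $-H/\alpha$ has the same form, with the indices exchanged and $1/\alpha$ in place of $\alpha$. So it is enough to control the orbits with $H\ge0$.

In this section $\cO_m$ denotes a function vanishing to order $m$ on $\{\xi_1=\bar\xi_1=0\}$, and a \emph{family} $K_s(\xi)$ is a real analytic germ at $(s,\xi)=0$. Two families are \emph{equivalent} if $K'_s=u_s\cdot K_s\circ\Phi_s$, where $u_0(0)\ne0$ and $\Phi_s$ is an analytic family of real symplectic maps with $\Phi_0(0)=0$. A family is \emph{stable} if for every neighbourhood $W$ of $0$ there is a neighbourhood $W'$ such that, for all small $s\ge0$, the orbits on $\{K_s=0\}$ that meet $W'$ stay in $W$. Equivalence preserves stability.

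\begin{prop}\label{prop:stable}
Let $L_s=I_2-s-\rho(s)I_1$, where $\rho$ is real analytic and $\rho(0)=\alpha>0$ is a Bruno number. Then every family $K_s=L_s+\cO_3$ is stable.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Lyapunov's centre theorem \cite[\S16]{SM}, there is a real analytic invariant surface tangent at $0$ to $\{\xi_1=0\}$. We use Darboux's theorem for submanifolds and the convergence of the normal form in one degree of freedom. They allow us to assume that this surface is $\{\xi_1=0\}$ and that $H=h_0(I_2)+\cO_2$, with $h_0(0)=0$ and $h_0'(0)=1$.

After division by $h_0'(I_2)$, the linearized flow in the normal direction is an analytic $SL(2,\R)$ cocycle $B(t,\xi_2)$ over $\xi_2\mapsto e^{it}\xi_2$. At the origin $B(t,0)=e^{tD_0}$ is the rotation by $-\alpha t$. The eigenvalues of $B(2\pi,0)$ are distinct. So the functional calculus gives a real traceless analytic matrix $D(\xi_2)$ with
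\[D(0)=D_0,\qquad e^{2\pi D}=B(2\pi,\cdot),\qquad B(t,\xi_2)D(\xi_2)=D(e^{it}\xi_2)B(t,\xi_2).\]
Then $\tilde B=Be^{-tD}$ is a $2\pi$-periodic cocycle, equal to the identity at $\xi_2=0$. Its mean $A(\xi_2)$ over $t$ satisfies $A(e^{it}\xi_2)\tilde B(t,\xi_2)=A(\xi_2)$. Hence $A$ conjugates $B$ to $\exp(tADA^{-1})$, and both $ADA^{-1}$ and $\det A$ depend only on $I_2$. Multiplying $A$ by a matrix depending on $I_2$, we arrange that $\det A=1$ and that $ADA^{-1}$ is a multiple of $D_0$. The time-one map of a Hamiltonian quadratic in $(x_1,y_1)$ realizes this change of frame. It gives
\[H=h_0(I_2)+h_1(I_2)I_1+\cO_3.\]
Therefore $H-h_0(s)$ is a unit times $L_s+\cO_3$, with $\rho=-h_1/h_0'$, and Proposition \ref{prop:stable} applies.
\end{proof}

\subsection{Families without twist}
Consider the following two properties, in which $j\ge2$.
\begin{itemize}
\item[(T0)] $K$ is equivalent to a family whose member at $s=0$ is $L_0+\tau I_1^j+\cO_{2j+1}$, with $\tau\ne0$.
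\item[(T1)] $K$ is equivalent to $L_s+\tau(s)I_1^j+\cO_{2j+1}$, with $\tau\not\equiv0$.
\end{itemize}

We describe one normalizing step. Let $K=L_s+P$ with $P=\cO_m$ and $m\ge3$. Substituting $s+\rho I_1$ for $I_2$, write $P=\tilde P+gL_s$, where $\tilde P,g=\cO_m$ and $\tilde P=\sum P_\mu(s)\mu$. Each monomial $\mu$ is $\xi_1^b\bar\xi_1^d$ times $\xi_2^l$ (if $l\ge0$) or $\bar\xi_2^{-l}$ (if $l<0$). Call $b+d$ its degree and put $k=b-d$. Then $\{\mu,L_s\}=i(l-k\rho)\mu$. Let $T$ be the part of $\tilde P$ of degree less than $2m-2$, and $[T]$ the part of $T$ with $k=l=0$. Summing over the monomials of $T-[T]$, put
\begin{equation}\label{eq:step}
\chi=\sum\frac{P_\mu\,\mu}{i(l-k\rho)},\qquad K^+=(1-g)\,K\circ\Phi^1_\chi=L_s+[T]+\cO_{2m-2}.
\end{equation}
This is an equivalence of germs, because $\alpha$ is irrational and $k$ is bounded. If $[T]\not\equiv0$, then (T1) holds.

We want to iterate \eqref{eq:step} on a fixed compact set $\Sigma$ of parameters containing a segment $[0,s_0]$. If $\rho$ is constant, take $\Sigma=[0,s_0]$ and $\alpha'=\alpha$. Otherwise $\rho=\alpha\pm\sigma^v$ for some $v\geq1$ and a real local coordinate $\sigma(s)$ with $\sigma(0)=0$, $\sigma'(0)>0$. In this case take
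\[\Sigma=\{|\sigma|\le\sigma_0,\ |\arg\sigma|\le\pi/2v\},\]
where $\sigma_0$ is small and $\alpha'=\alpha\pm\sigma_0^v$ is a Bruno number. Then $\rho$ maps $\Sigma$ bijectively onto a half-disc centred at $\alpha$, whose boundary meets $\R$ at $\alpha$ and $\alpha'$. Hence the zeros of $l-k\rho$ in $\Sigma$ are real, positive and simple. In both cases, for $(k,l)\ne0$ and $|k|\le n$,
\begin{equation}\label{eq:div}
|l-k\rho|\ge\Delta(n):=\min(\Delta_\alpha(n),\Delta_{\alpha'}(n))\quad\text{on }\partial\Sigma.
\end{equation}

We work on polydiscs $|\xi_j|,|\bar\xi_j|\le r_j$, with $r_1\le r_2$ and $|s|+|\rho|r_1^2\le r_2^2/2$ on $\Sigma$. Let $\|f\|$ be the sum of the suprema on $\Sigma\times\text{polydisc}$ of all terms in the Taylor series of $f$ in $\xi,\bar\xi$. Then $\|\tilde P\|\le\|P\|$ and $\|g\|\le2\|P\|/r_2^2$.

\begin{lem}\label{lem:poles}
Suppose that (T1) fails for $K=L_s+P$, where $P=\cO_m$ is holomorphic near $\Sigma\times\text{polydisc}$. Then the coefficients of $\chi$ in \eqref{eq:step} have no poles in $\Sigma$.
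\end{lem}

\begin{proof}
Suppose not. Let $n<2m-2$ be the lowest degree in which there is a pole, say at $s_*>0$. Perform \eqref{eq:step} using only the monomials of degree less than $n$. This is holomorphic near $\Sigma$ and does not change the part $T_n$ of degree $n$. So we may assume $m=n$.

Now perform \eqref{eq:step} as a germ at $s=0$, and let $\chi_n$ be the part of $\chi$ of degree $n$. Modulo $L_s$ and $\cO_{2n-1}$, the function $K^+$ is the sum of $\frac12\{T_n,\chi_n\}$ and the part of $\tilde P$ of degree $2n-2$. Only pairs of conjugate monomials contribute to the coefficient of $I_1^{n-1}$ in the bracket. Since $b^2-d^2=nk$, the coefficient of $I_1^{n-1}$ in $K^+$, modulo $L_s$, is
\[\tau(s)=P_{I_1^{n-1}}(s)-\frac n2\sum_{\deg\mu=n,\ k\neq0}\frac{k\,s^{|l|}P_\mu(s)P_{\bar\mu}(s)}{l-k\rho(s)}.\]
We have $\tau\equiv0$ near $s=0$, since otherwise one more step would give (T1). As $\tau$ is meromorphic near the connected set $\Sigma$, it vanishes identically.

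For every monomial with $l=k\rho(s_*)$, we have $k/(l-k\rho(s))=1/(\rho(s_*)-\rho(s))$. By reality, $P_\mu P_{\bar\mu}=|P_\mu|^2$ at $s_*$. So the residue of $\tau$ at $s_*$ is a non-zero multiple of $\sum s_*^{|l|}|P_\mu(s_*)|^2$, taken over these monomials. This sum is positive, a contradiction.
\end{proof}

\begin{lem}\label{lem:conv}
Let $K=L_s+\cO_3$.
\begin{enumerate}
\item If (T1) fails, then $K$ is stable.
\item If (T0) fails and $K_0=L_0+\cO_n$ with $n\ge3$, then a convergent composition of steps \eqref{eq:step}, independent of $s$ and with $\chi,g=\cO_n$, transforms $K_0$ into $L_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Iterate \eqref{eq:step} with $m_i=2^i+2$. At each step $[T]=0$. By Lemma \ref{lem:poles}, \eqref{eq:div} and the maximum principle, $\|\chi\|\le\|P\|/\Delta(2m_i)$.

Put $|f|=\|f\|/r_1^2$. Shrinking both radii by a factor $e^{-\varsigma}$ gives $|\{f,f'\}|\le C\varsigma^{-2}|f||f'|$. Suppose that $|P|\le1$ at step $i$, which holds for $i=0$ if $r_1$ is small. Let $\theta_i=\theta\,8^{-i}\Delta(2m_i)$, with $\theta$ a small constant. Multiply $r_1$ by $\theta_i^{2^{-i}}$. Since $P=\cO_{m_i}$, we now have $|P|\le\theta_i$, so $|\chi|\le\theta\,8^{-i}$ and $\|g\|\le2\theta_i$. Next shrink both radii with $\varsigma=2^{-i}/100$. The Lie series converges, and the new remainder satisfies $|P^+|\le C\theta_i\le1$.

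The product $\prod\theta_i^{2^{-i}}$ is positive, because $\alpha$ and $\alpha'$ are Bruno numbers. So the units and the transformations converge on a fixed polydisc, uniformly for $s\in[0,s_0]$. We get $u_s\cdot K_s\circ\Phi_s=L_s$, where the maps $\Phi_s$ fix $0$ and are uniformly bi-Lipschitz near it. As $L_s$ preserves $I_1$ and $I_2$, the family is stable.

(2) Run the same iteration with $s$ frozen at $0$, that is, with $\Sigma=\{0\}$. No divisor vanishes, and $[T]=0$ at each step because (T0) fails.
\end{proof}

Part (2) is a version of the theorem of R\"ussmann \cite{Ru2}.

\subsection{Proof of Proposition \ref{prop:stable}}
We use Moser's small twist theorem \cite{Mo}, \cite[\S\S32--34]{SM}. It states that for each $d>0$ there is $\epsilon>0$ with the following property. Let $\theta_0\in\R$ and $0<\gamma\le1$, and let
\[(\theta,y)\mapsto(\theta+\theta_0+\gamma y+f,\ y+g)\]
be a real analytic map with the intersection property. If $|f|+|g|\le\epsilon\gamma$ on the complex $d$-neighbourhood of $\T\times[0,1]$, then the map has an invariant curve that is a graph over $\T$.

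Near $I_1=r>0$, and for $s$ small in terms of $r$, the level $\{K_s=0\}$ is a graph over $(I_1,\phi_1,\phi_2)$. Its return map to $\{\phi_2=0\}$ is exact symplectic, so it has the intersection property. An invariant curve gives an invariant torus, which confines the orbits starting in $\{I_1<r/2\}$. Moreover $I_2=O(I_1+|s|)$ on the level. It therefore suffices to find such curves for arbitrarily small $r$ and all $s$ small in terms of $r$.

Suppose that (T0) holds. This is the case of Arnold and Moser. For $s=0$, on $r\le I_1\le2r$ with $I_1$ rescaled by $r$, the twist is of order $r^{j-1}$ and the perturbation is $O(r^{j-1/2})$. The twist theorem applies for small $r$, and it still applies for $s$ close enough to $0$.

By Lemma \ref{lem:conv}(1), it remains to treat the case where (T0) fails and $K_s=L_s+\tau(s)I_1^j+\cO_{2j+1}$ with $\tau\not\equiv0$. Then $\tau$ vanishes at $0$, to some order $v\ge1$. The transformation of Lemma \ref{lem:conv}(2), with $n=2j+1$, preserves this form. So we may assume that $K_0=L_0$, which settles the level $s=0$.

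We now normalize in powers of $s$. Suppose that, for some $i\ge1$,
\[K_s=I_2-F(s,I_1)+s^iP+s^{i+1}\cO_{2j+1},\qquad P=P(\xi)=\cO_{2j+1},\]
where $F=s+\rho I_1-\tau I_1^j+sO(I_1^{j+1})$. This holds for $i=1$. Write $P=\tilde P+gL_0$ and solve $\{\chi,L_0\}=\tilde P-[\tilde P]$. The solution converges on a smaller polydisc, since the Bruno condition gives $|l-k\alpha|\ge C^{-1}e^{-|k|}$. Then $(1-s^ig)K_s\circ\Phi^1_{s^i\chi}$ has the same form with $i+1$ in place of $i$.

After $v$ steps, $K_s=I_2-F(s,I_1)+O(s^{v+1})$. In view of the term $\tau I_1^j$,
\[\partial^2_{I_1}F=s^{v'}b(I_1)+O(s^{v'+1}),\qquad1\le v'\le v,\quad b\not\equiv0.\]
Choose $r$ small with $b(r)\ne0$. On a small fixed annulus around $I_1=r$, the return map has a twist of order $s^{v'}$ and a perturbation $O(s^{v+1})$. The twist theorem applies for all small $s>0$. \qed

\section{Appendix: Results on canonical maps}

The first statement is a quantitative Hamiltonian version of the splitting lemma of Forstneri\v c \cite{Fo}. It relies on H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}: on a bounded pseudoconvex open subset of $\C^n$, the operator $\bar\partial$ has a linear right inverse on closed $(0,1)$-forms, whose $L^2$ norm is polynomially bounded in terms of the diameter.

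\begin{prop}\label{prop:split}
Let $\Lambda\ge2$ and $\nu>0$. Let $\Psi$ be continuous, with $\Psi(z,w,t)\ge\Psi(0,0,t)$, and plurisubharmonic on $X=\{\Psi<\nu\}\subset\{|z|,|w|<\Lambda,\ |\im t|<3\}$. Let $\varphi:X\to[0,1]$ equal $1$ on the axis. Suppose that $\Psi/\nu$ and $\varphi$ are locally $\Lambda$-Lipschitz on $X$, and invariant under $\cR_\tau$ and the real involution.

There is $C=C(N)$ such that every canonical map $\gamma$ on $\{0<\varphi<1\}$ with $\|\gamma\|\le\Lambda^{-C}$ satisfies $\gamma\circ\Phi'=\Phi$, for canonical maps $\Phi$ and $\Phi'$ defined respectively on
\[\{\Psi<\nu/2,\ \varphi<3/4\}\quad\text{and}\quad\{\Psi<\nu/2,\ \varphi>1/4\},\]
with $\|\Phi\|,\|\Phi'\|\le\Lambda^C\|\gamma\|$. These maps are limits of compositions of time-one maps of Hamiltonians, which for $\Phi'$ are $\cO_N$. The Hamiltonians depend holomorphically on parameters. They are real if $\gamma$ is real, and $\cR_\tau$-invariant if $\gamma$ commutes with $\cR_\tau$ and has an invariant primitive $S$.
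\end{prop}

\begin{proof}
Let $\varsigma_j=(1-2^{-j})/4$ and $X_j=\{\Psi<(1-2\varsigma_j)\nu\}$. Suppose that $\gamma_j=\id+v$, with primitive $S$, is defined on $X_j\cap\{\varsigma_j<\varphi<1-\varsigma_j\}$; initially $\gamma_0=\gamma$. Passing from $j$ to $j+1$ leaves a margin of order $2^{-j}/\Lambda$, which we divide among the estimates below. Write $\Lambda_j$ for any bound of the form $(2^j\Lambda)^C$.

Put $\chi=\lambda(v)-S$. Expanding $\gamma_j^*\lambda=\lambda+dS$ at fixed $t$ gives $\iota_vd\lambda=-d\chi+O(|v||Dv|)$. Hence $\gamma_j$ and $\Phi^1_\chi$, together with their primitives, agree up to $\Lambda_j\|\gamma_j\|^2$.

Let $\vartheta=\min(1,\max(0,3\varphi-1))$. The form $\chi\bar\partial\vartheta$, extended by zero, is closed on a pseudoconvex sublevel set of $\Psi$ between $X_{j+1}$ and $X_j$. Solve $\bar\partial f=\chi\bar\partial\vartheta$ there, in the coordinates $(z,w,e^{it})$. We use H\"ormander's right inverse, averaged over $\cR_\tau$ and the real involution. Then
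\[\chi_j=\vartheta\chi-f\ \text{ on }\{\varphi<1-\varsigma_j\},\qquad\chi'_j=(\vartheta-1)\chi-f\ \text{ on }\{\varphi>\varsigma_j\}\]
are holomorphic, and $\chi_j-\chi'_j=\chi$. By the mean value inequality they are bounded by $\Lambda_j\|\gamma_j\|$ on slightly smaller sets. Subtract from both the Taylor polynomial of $\chi'_j$ in $(z,w)$ of degree $N-1$ along the axis. It is defined on the whole sublevel set, since $\Psi\ge\Psi(0,0,t)$, and it obeys a bound of the same form.

Now $\gamma_{j+1}=\Phi^{-1}_{\chi_j}\circ\gamma_j\circ\Phi^1_{\chi'_j}$ satisfies $\|\gamma_{j+1}\|\le\Lambda_j\|\gamma_j\|^2$. So $\|\gamma_j\|\to0$ superexponentially. We take
\[\Phi=\lim_j\Phi^1_{\chi_0}\circ\dots\circ\Phi^1_{\chi_j},\qquad\Phi'=\lim_j\Phi^1_{\chi'_0}\circ\dots\circ\Phi^1_{\chi'_j}.\]
Every operation used is holomorphic in the parameters and respects the symmetries.
\end{proof}

The second statement is the standard elimination of terms that are far from resonance.

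\begin{prop}\label{prop:cone}
Let $K_s$ be as in \eqref{eq:family}, with $P_0,P_1=\cO_N$ real, holomorphic and bounded by a small $\epsilon$ on $\{|z|,|w|,|\im t|<1\}$. There is a real canonical map that fixes the axis, is holomorphic and $O(\epsilon)$-close to the identity on $\{|z|,|w|<1/4,\ |\im t|<1/2,\ |s|<a/8\}$, and transforms $K_s$ into $(a+s)c+P$. Here $P=\cO_N$ is $O(\epsilon)$ and contains only monomials $c^{j/2}e^{i(n\theta+lt)}$ with $|l+an|\le aj/4$.
\end{prop}

\begin{proof}
For $f=\sum f_{jnl}(s)c^{j/2}e^{i(n\theta+lt)}$ put $\|f\|_\varrho=\sum\sup_{|s|\le a/8}|f_{jnl}|\varrho^je^{|l|/2}$. Define $\|f\|'_\varrho$ in the same way with an extra factor $j$. Then $\|\{f,g\}\|_\varrho\le\varrho^{-2}\|f\|'_\varrho\|g\|'_\varrho$.

Let $\Pi$ be the projection onto the unwanted monomials. For these, $|l+(a+s)n|\ge aj/8$. So the solution of $D_{(a+s)c}\chi=\Pi P$ satisfies $\|\chi\|'_\varrho\le C\|\Pi P\|_\varrho$. The map $\Phi^1_\chi$ replaces $P$ by $P-\Pi P-\{\chi,P\}$ plus terms quadratic in $\Pi P$.

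Iterate on the radii $\varrho_i=(1+2^{-i})/4$, and let $b_i=\|\Pi P\|_{\varrho_i}$ and $B_i=\|P\|'_{\varrho_i}$ at step $i$. Then
\[b_{i+1}\le CB_ib_i+C2^ib_i^2,\qquad B_{i+1}\le B_i+C2^ib_i.\]
As $b_0,B_0=O(\epsilon)$, induction gives $b_i=O(4^{-i}\epsilon)$ and $B_i=O(\epsilon)$. The compositions therefore converge.
\end{proof}

\end{document}
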